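\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.54cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcl}{\mathcal L}\newcommand{\X}{\mathcal X}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}\newcommand{\bh}{\mathbf h}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{hyp}{Hypothesis}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large\bfseries Selection of pulled fronts without dissipation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the marginal stability conjecture for a class of Hamiltonian lattices that contains the Frenkel--Kontorova chain at every coupling strength. For an open and dense set of steep initial data, of arbitrary size, the leading part of the solution converges to one of two traveling fronts. The front moves at the linear spreading speed with Bramson's logarithmic delay. For the Frenkel--Kontorova chain it is a monotone supersonic kink. We assume neither existence nor spectral stability of a front, and we use no dissipation, comparison principle or integrability. The proof rests on a hidden contraction: in an exponentially weighted norm that moves with the linear spreading speed, the distance between any two solutions is nonincreasing. A local form of this inequality shows that the front acts on the leading edge as an absorbing wall, whatever happens in its wake.
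\end{abstract}

\section{Introduction}

A row of coupled pendula, balanced upright, is one of the simplest extended systems in an unstable state. If a few of them are pushed, the fall spreads along the row. The angles, measured from the upright position, solve the Frenkel--Kontorova equation \cite{BK}
\begin{equation}\label{e:FK}
\ddot u_n=\kappa(u_{n+1}-2u_n+u_{n-1})+\sin u_n,\qquad n\in\Z .
\end{equation}
One would like to know how fast the fall spreads, and whether its edge takes a shape that does not depend on the push.

\textbf{The marginal stability conjecture.}
The linearization at an unstable state singles out a speed $c_*$ and a spatial decay rate $\eta_*$ through a pinched double root of the dispersion relation. The conjecture \cite{DL,vS} says that, unless the nonlinearity accelerates the invasion, steep initial data select a traveling front with this speed. Such fronts are called \emph{pulled}. Their position is expected to obey the universal law $c_*t-\frac{3}{2\eta_*}\log t+O(1)$ \cite{EvS}, which Bramson proved for the Fisher--KPP equation \cite{Br}. Avery and Scheel \cite{AS} gave the first general proof that does not use a comparison principle. For scalar parabolic equations they showed that a marginally spectrally stable front with a stable wake is selected by an open set of steep data close to it.

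\textbf{Conservative dynamics.}
The double root criterion comes from plasma physics \cite{Be}, and it makes no reference to dissipation. The nonlinear theory does. It uses smoothing, a spectral gap in the wake, and relaxation of the solution to a front. None of these is evident for \eqref{e:FK}. The flow is Hamiltonian and reversible, the energy released by the instability stays in the chain, and the invaded region has no reason to settle down. We show that selection takes place all the same.

\begin{thm*}
For every $\kappa>0$ and an open and dense set of steep initial data, the leading part of the solution of \eqref{e:FK} converges, up to sign, to one fixed traveling kink. Its position is $c_*t-\frac{3}{2\eta_*}\log t+x_\infty+o(1)$.
\end{thm*}

To our knowledge this is the first proof of front selection for a conservative system that does not rely on integrability. In contrast to \cite{AS}, the result is global in the initial data and has no spectral hypothesis.

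\textbf{Earlier work.}
With a comparison principle, the delay is well understood on the line \cite{Br,HNRR} and on the lattice \cite{BFRZ}. Without one, it is known for the nonlocal Fisher--KPP equation \cite{BHR}. The theorem of \cite{AS} was extended to reaction--diffusion systems in \cite{Av}, and selection of pushed pattern-forming fronts was proved in \cite{ACR}. The review \cite{AHS} describes the state of the subject. For \emph{damped} wave equations, critical fronts are locally stable \cite{GR} and bistable fronts are globally attracting \cite{GJ}. In the conservative case, precise invasion asymptotics are available for integrable equations, notably for the modulational instability of the cubic Schr\"odinger equation \cite{BM}. Their persistence without integrability is conjectured in \cite{BLMT}. Supersonic kinks of \eqref{e:FK} with sufficiently large speeds were constructed variationally in \cite{KZ}.

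\subsection{Setup and main results}

We consider the Hamiltonian lattice
\begin{equation}\label{e:eq}
\ddot u_n=\sum_{j=1}^R\kappa_j\,(u_{n+j}-2u_n+u_{n-j})+f(u_n),\qquad n\in\Z .
\end{equation}

\begin{hyp}[Attractive coupling]\label{h:1}
We have $\kappa_1>0$ and $\kappa_j\ge0$ for all $j$.
\end{hyp}

\begin{hyp}[On-site force]\label{h:2}
The function $f\in C^2(\R)$ satisfies $f(0)=0$, $f'(0)=1$ and $-3\le f'\le1$. The potential $V(u)=-\int_0^uf$ is bounded below.
\end{hyp}

The linearization at $u=0$ has the solutions $e^{\Lambda(\nu)t-\nu n}$, where
\[
\Lambda(\nu)^2=1+2\sum_j\kappa_j(\cosh j\nu-1).
\]
On $(0,\infty)$ the function $\Lambda$ is superlinear, and $\Lambda''>0$ by \eqref{e:alpha} below. Hence $\Lambda(\nu)/\nu$ has a unique minimizer $\eta_*>0$. We set
\[
c_*=\frac{\Lambda(\eta_*)}{\eta_*}=\Lambda'(\eta_*),\qquad \lambda=c_*\eta_*,\qquad \alpha=\tfrac12\Lambda''(\eta_*)>0 .
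\]
The linear spreading speed $c_*$ exceeds the speed of sound $(\sum j^2\kappa_j)^{1/2}$.

Write $\bu_n=(u_n,\dot u_n)$. The space $\X$ of \emph{steep} data has the norm
\[
\|\bu\|_\X=\sup_{n\le0}|\bu_n|+\sum_{n>0}n^2e^{\eta_*n}|\bu_n| .
\]
It contains all bounded data that vanish for large $n$. Since $f$ is Lipschitz, bounded data have unique global solutions. For finitely supported data $\bphi=(\phi,\phi')$ we put $\mathfrak m(\bphi)=\sum_n e^{\eta_*n}(\phi_n'+\lambda\phi_n)$.

\begin{thm}\label{t:main}
Assume Hypotheses \ref{h:1} and \ref{h:2}. There are two traveling fronts $u_n(t)=q_\pm(n-c_*t)$ of \eqref{e:eq}, with $q_\pm(x)\sim\pm xe^{-\eta_*x}$ as $x\to\infty$, and a continuous function $\beta:\X\to\R$, such that the following holds for the solution with initial datum $\bu^0\in\X$.
\begin{itemize}
\item[(i)] Suppose $\pm\beta(\bu^0)>0$, and let
\[
X(t)=c_*t-\frac3{2\eta_*}\log t+\frac1{\eta_*}\log|\beta(\bu^0)|,\qquad x=n-X(t).
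\]
For each $\eps>0$, all large $t$, and $|x|\le t^{1/4}$,
\begin{equation}\label{e:conv}
|u_n(t)-q_\pm(x)|+|\dot u_n(t)+c_*q_\pm'(x)|\le C\,t^{-1/3+\eps}\jb{x}e^{-\eta_*x}.
\end{equation}
The left side tends to zero uniformly in $n\ge X(t)-\frac1{4\eta_*}\log t$.
\item[(ii)] The set $\mathcal U=\{\beta\neq0\}$ is open and dense in $\X$. Every datum can be moved into $\mathcal U$ by an arbitrarily small change of a single velocity. If $\bphi$ is finitely supported and $\mathfrak m(\bphi)\ne0$, then $\delta\bphi\in\mathcal U$ for all small $\delta>0$.
\item[(iii)] If $\beta(\bu^0)=0$, then $\bu_n(t)\to0$ uniformly in $n\ge c_*t-\frac7{4\eta_*}\log t$.
\end{itemize}
\end{thm}

The fronts $q_\pm$ depend only on the equation. For the row of pendula we can identify them.

\begin{thm}\label{t:kink}
Assume in addition that for some $u_*>0$ we have $f>0$ on $(0,u_*)$, $f'(u_*)<0$, and $f(2u_*-u)=-f(u)$ on $[0,2u_*]$. Then $q_+$ is nonincreasing and $q_+(-\infty)=2u_*$. In particular, for \eqref{e:FK} the profile $q_+=-q_-$ is a monotone kink from $2\pi$ to $0$.
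\end{thm}

As the front passes, each pendulum therefore makes one full turn and comes back toward the upright position. The state behind the front is unstable, so the assumption of a stable wake in \cite{AS} fails here.

\begin{remark}
The restriction to $\mathcal U$ cannot be removed. By Proposition \ref{p:far}, $\beta$ takes both signs, so it vanishes at some nonzero data. Theorem \ref{t:main} says nothing about the solution more than a multiple of $\log t$ behind the front; see Section \ref{s:disc}.
\end{remark}

\subsection{Overview and preliminaries}

\noindent\textbf{Sketch of the main proof.}
In the variable $v_n=e^{\eta_*(n-c_*t)}u_n$, equation \eqref{e:eq} becomes a \emph{damped} lattice wave equation. The difference of two solutions solves the same equation with a time-dependent potential $m$, about which we know only that $0\le m\le4$. The damping turns out to be always strong enough to dominate such a potential. This gives a contraction for arbitrarily large solutions.

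A polynomial bound on $u$ makes $v$ negligible behind the front, and $m$ is negligible ahead of it. The nonlinearity is thus a source confined to a thin layer. We bound this source by the energy that flows into the layer, and we bound that energy by comparing $v$ with its mirror image. The two estimates close and show that the layer acts as a Dirichlet boundary. Applied to one solution, this yields the $t^{-3/2}$ decay of the leading edge, and with it the delay. Applied to two translates of a solution, it shows that the translates form a Cauchy sequence. The limit is the front.

The picture of a Dirichlet boundary is due to \cite{Br,EvS,HNRR}. Moving exponential weights are a standard tool near solitary waves of Hamiltonian systems \cite{PW,FP}. They were used to bound spreading speeds in \cite{CE}, and energies like ours appear for damped waves in \cite{GR,GJ}. The new ingredients are the global contraction of Proposition \ref{p:energy} and the absorption estimate of Proposition \ref{p:wall}.

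\noindent\textbf{Outline of the paper.}
Sections \ref{s:energy} and \ref{s:lin} contain the energy and kernel estimates, which are combined in Section \ref{s:wall}. Section \ref{s:edge} describes the leading edge. Theorems \ref{t:main} and \ref{t:kink} are proved in Sections \ref{s:main} and \ref{s:kink}.

\noindent\textbf{Notation.}
From now on $c=c_*$, $\eta=\eta_*$, and $\xi=\xi_n(t)=n-ct$. We write $\jb x=(1+x^2)^{1/2}$ and $x_+=\max(x,0)$, and $e_1,e_2$ is the standard basis of $\R^2$. The norm of $\ell^2(\Z)$ is $\|\cdot\|$, and $(\nabla_jw)_n=w_{n+j}-w_n$. Boldface pairs a sequence with its time derivative. The constants $C,\delta>0$ may change from line to line, and $\eps>0$ is arbitrarily small.

\section{Contraction in the comoving frame}\label{s:energy}

Let $A_j=\kappa_j\cosh j\eta$ and $B_j=\kappa_j\sinh j\eta$, and omit from all sums the indices with $\kappa_j=0$. From the definition of $\Lambda$,
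\begin{equation}\label{e:key}
\lambda c=\sum_jjB_j,\qquad
\lambda^2-1-\sum_j\frac{B_j^2}{A_j}=\sum_j\kappa_j\frac{(\cosh j\eta-1)^2}{\cosh j\eta}>0 .
\end{equation}
By Cauchy--Schwarz it follows that
\begin{equation}\label{e:alpha}
\lambda\Lambda''(\eta)=\sum_jj^2A_j-\lambda^{-2}\Big(\sum_jjB_j\Big)^2>0 .
\end{equation}
These computations are valid at any $\eta>0$, with $\lambda=\Lambda(\eta)$ and $c=\Lambda'(\eta)$.

For a solution $u$ of \eqref{e:eq} we always write $v_n=e^{\eta\xi}u_n$. Then $\mcl v=-e^{\eta\xi}(u-f(u))$, where
\[
(\mcl v)_n=\ddot v_n+2\lambda\dot v_n-\sum_j\big[A_j(v_{n+j}-2v_n+v_{n-j})-B_j(v_{n+j}-v_{n-j})\big].
\]
If $\tilde u$ is a second solution, possibly zero, then $w=v-\tilde v$ satisfies
\begin{equation}\label{e:w}
\mcl w+mw=0,\qquad 0\le m_n(t)\le4,\qquad m_n\le C(|u_n|+|\tilde u_n|).
\end{equation}
Here $m_n$ is the mean value of $1-f'$ between $\tilde u_n$ and $u_n$. Define
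\[
E(w)=\tfrac12\Big(\|\dot w+\lambda w\|^2+\lambda^2\|w\|^2+\sum_jA_j\|\nabla_jw\|^2\Big),\qquad
D(w)=\|\dot w\|^2+\|\nabla_1w\|^2+\sum_nm_nw_n^2 .
\]
The energy $E(w)$ is equivalent to $\|\bw\|^2$.

\begin{prop}[Contraction]\label{p:energy}
If $\mcl w+mw=h$ in $\ell^2$ and $0\le m\le4$, then
\[
\frac{d}{dt}E(w)+\delta D(w)\le\sum_nh_n(\dot w_n+\lambda w_n).
\]
\end{prop}

\begin{proof}
Multiply by $\dot w+\lambda w$ and sum over $n$. Since $\sum_n w_n(w_{n+j}-w_{n-j})=0$, the left side equals
\[
\frac{d}{dt}E(w)+\lambda\|\dot w\|^2+\sum_j\Big[\lambda A_j\|\nabla_jw\|^2+B_j\sum_n\dot w_n(w_{n+j}-w_{n-j})\Big]+\sum_nm_n(w_n\dot w_n+\lambda w_n^2).
\]
For $0<s<1$ the two indefinite terms are controlled by
\[
2B_j\|\dot w\|\|\nabla_jw\|\le s\lambda A_j\|\nabla_jw\|^2+\frac{B_j^2}{s\lambda A_j}\|\dot w\|^2,
\qquad m|w\dot w|\le s\lambda mw^2+\frac{\dot w^2}{s\lambda}.
\]
The second inequality uses $m\le4$. The remaining coefficient of $\|\dot w\|^2$ is $\lambda-(s\lambda)^{-1}(1+\sum B_j^2/A_j)$. By \eqref{e:key} it is positive when $s$ is close to $1$.
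\end{proof}

We call a solution \emph{$T$-tame} on a time interval if there
\[
|\bu_n(t)|\le T^3\min\{1,\jb\xi e^{-\eta\xi}\}\qquad\text{for all }n .
\]

\begin{lemma}\label{l:apriori}
For data in $\X$ we have $|\bu_n(t)|\le C\min\{\jb t^{3/2},e^{-\eta\xi}\}$, where $C$ depends only on bounds for $\sup_n|\bu_n(0)|$ and $\|\bv(0)\|$. In particular, the solution is $T$-tame on $[0,T]$ for large $T$.
\end{lemma}

\begin{proof}
Proposition \ref{p:energy} with $\tilde u=0$ bounds $\|\bv(t)\|$, which gives the second bound. For the first, let $T\ge1$, $\chi_n=e^{-|n-n_0|/T}$, and
\[
\mathcal E_n=\tfrac12\dot u_n^2+\tfrac14\sum_j\kappa_j\big[(u_{n+j}-u_n)^2+(u_{n-j}-u_n)^2\big]+V(u_n)-\inf V\ge0 .
\]
Then
\[
\frac d{dt}\sum_n\chi_n\mathcal E_n=-\frac12\sum_{n,j}\kappa_j(\nabla_j\chi)_n(\nabla_ju)_n(\dot u_n+\dot u_{n+j})\le\frac CT\sum_n\chi_n\mathcal E_n .
\]
The sum is $O(T)$ initially, so $\dot u_{n_0}^2\le CT$ on $[0,T]$. Now integrate in time.
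\end{proof}

We need a local form of the contraction. Fix a smooth cutoff $0\le\chi\le1$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

\begin{lemma}\label{l:local}
Let $w$ solve \eqref{e:w} and let $\ell$ be large. Put $z_n=\chi(\xi/\ell)w_n$ and $W(t)=\max\{|\bw_n(t)|:\ell/2\le|\xi|\le3\ell\}$. Then
\[
\frac d{dt}E(z)+\delta\big(D(z)+\ell^{-2}E(z)\big)\le C\ell^{-1}W^2 .
\]
\end{lemma}

\begin{proof}
With $\chi_n=\chi(\xi/\ell)$ we have $\mcl z+mz=h$, where
\[
h_n=2\dot\chi_n\dot w_n+(\ddot\chi_n+2\lambda\dot\chi_n)w_n-\sum_{j,\pm}(A_j\mp B_j)(\chi_{n\pm j}-\chi_n)w_{n\pm j}.
\]
This vanishes unless $\ell-R\le|\xi|\le2\ell+R$. Write $w_{n\pm j}=w_n+(w_{n\pm j}-w_n)$. The total coefficient of $w_n$ is then $2\ell^{-1}\chi'(\xi/\ell)(\sum jB_j-\lambda c)+O(\ell^{-2})$, which is $O(\ell^{-2})$ by \eqref{e:key}. Therefore
\[
|h_n|\le C\ell^{-1}\Big(|\dot w_n|+\sum_{|j|\le R}|w_{n+j}-w_n|\Big)+C\ell^{-2}W .
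\]
On the support of $h$ we have $|\dot z_n+\lambda z_n|\le C(\chi_n+\ell^{-1})W$. Moreover, $\chi_n\dot w_n$ and $\chi_n(w_{n+j}-w_n)$ differ from $\dot z_n$ and $z_{n+j}-z_n$ by $O(W/\ell)$. Summing over $O(\ell)$ sites gives
\[
\sum_n|h_n||\dot z_n+\lambda z_n|\le C\ell^{-1/2}WD(z)^{1/2}+C\ell^{-1}W^2 .
\]
Apply Proposition \ref{p:energy}, Young's inequality, and the Poincar\'e inequality $E(z)\le C\ell^2D(z)$.
\end{proof}

\section{Linear estimates}\label{s:lin}

Let $S(t,n)$ be the $2\times2$ matrix kernel of $\mcl w=0$. Solutions of \eqref{e:w} with polynomial growth satisfy
\begin{equation}\label{e:duh}
\bw_n(t)=\sum_{n'}S(t,n-n')\bw_{n'}(0)-\int_0^t\sum_{n'}S(t-s,n-n')e_2\,(mw)_{n'}(s)\,ds .
\end{equation}
A plane wave $e^{ikn+\mu t}$ solves $\mcl w=0$ when $\mu^2+2\lambda\mu+a+ib=0$, with
\[
a=2\sum_jA_j(1-\cos jk),\qquad b=2\sum_jB_j\sin jk .
\]
Both roots have negative real part exactly when $b^2<4\lambda^2a$. This holds for $0<|k|\le\pi$, because $a>0$ and Cauchy--Schwarz with \eqref{e:key} gives $b^2\le4(\lambda^2-1)a$. Near $k=0$ the roots are $\mu_\pm=-\lambda\pm\Lambda(\eta-ik)$, and
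\[
\mu_0(k):=\mu_+(k)+ick=-\alpha k^2+O(k^3).
\]
This is the marginal stability of the leading edge, the analogue of \cite[Hypothesis 1]{AS}. The spectral projection belonging to $\mu_+$ is
\[
\Pi(k)\bh=\frac{h_2-\mu_-h_1}{2\Lambda(\eta-ik)}\binom1{\mu_+},\qquad \bh=(h_1,h_2).
\]
Let $\vartheta$ be an even cutoff, equal to $1$ near $0$ and with small support. We split $S(t,n)=\Sigma(t,n-ct)+S_{\rm r}(t,n)$, where
\[
\Sigma(t,x)=\frac1{2\pi}\int\vartheta(k)\,e^{ikx+t\mu_0(k)}\Pi(k)\,dk .
\]
The symbol of $S_{\rm r}$ is smooth and periodic, and each of its derivatives decays exponentially in $t$. Integration by parts in $k$, after rescaling by $\jb t^{1/2}$ in the case of $\Sigma$, gives
\begin{equation}\label{e:ker}
|\partial_x^i\Sigma(t,x)|\le C\jb t^{-(1+i)/2}\big\langle x/\jb t^{1/2}\big\rangle^{-5}\quad(i=0,1),\qquad
|S_{\rm r}(t,n)|\le Ce^{-\delta t}\jb{n-ct}^{-5}.
\end{equation}

At time $t$, the \emph{mirror site} of $n$ is $n^*=2\lfloor ct\rfloor-n$. With $y=n-\lfloor ct\rfloor$ and $\theta=ct-\lfloor ct\rfloor$, the two sites have comoving positions $\xi=y-\theta$ and $\xi^*=-y-\theta$. For a source at $(s,n')$ put $\zeta=n'-cs$, $\sigma=t-s$, and
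\[
\Gamma(t,n;s,n')=S(\sigma,n-n')-S(\sigma,n^*-n').
\]
The mass and first moment of a vector $\bh$ placed at $\zeta$ are
\[
\rho_0(\bh)=h_2+2\lambda h_1,\qquad \rho_1(\bh,\zeta)=\zeta\rho_0(\bh)+ch_1 .
\]

\begin{lemma}\label{l:ker}
\begin{itemize}
\item[(a)] $|\Gamma|\le C\min\big\{\jb\xi\jb\zeta\jb\sigma^{-3/2},\ \jb\zeta\jb\sigma^{-1},\ \jb\xi\jb\sigma^{-1}\big\}$.
\item[(b)] Let $t\ge1$, $s\le t/2$ and $|\bh|\le1$. Then
\[
\Gamma\bh=\rho_1\frac{y\,e^{-y^2/4\alpha t}}{4\lambda\sqrt\pi(\alpha t)^{3/2}}\,e_1+\rho_0\mathbf R(t,n)+O\big(\jb\xi\jb\zeta^2(t^{-2}+st^{-5/2})\big),
\]
where $\mathbf R=O(\jb\xi t^{-3/2})$ does not depend on the source. If $|\xi|\le1$, then also
\[
e_1\cdot S(\sigma,n-n')\bh=\frac{\rho_0}{2\lambda\sqrt{4\pi\alpha t}}+O\big(\jb\zeta t^{-1}+st^{-3/2}\big).
\]
\item[(c)] Let $r\ge1$ and $|\bh_{n'}|\le\jb{n'/r}^3$. For $|\xi|\le2r$ and $t\le4r^2$,
\[
\Big|\sum_{n'}\Gamma(t,n;0,n')\bh_{n'}\Big|\le C\jb\xi\jb t^{-1/2}.
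\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e:ker}, the contribution of $S_{\rm r}$ obeys all the error bounds. The contribution of $\Sigma$ to $\Gamma$ is $\int_{\xi^*}^\xi\partial_x\Sigma(\sigma,x-\zeta)\,dx$, so \eqref{e:ker} gives (c) and the third bound in (a). Applied to $\bh$, this contribution also equals
\[
\frac i\pi\int\vartheta(k)\sin(ky)F(k)\,dk,\qquad F(k)=e^{-ik(\zeta+\theta)+\sigma\mu_0(k)}\Pi(k)\bh .
\]
Only the odd part $F_o$ of $F$ matters. Since $\mu_0+\alpha k^2=O(k^3)$, we have $|F_o|\le C|k|\jb\zeta e^{-\delta\sigma k^2}|\bh|$. Together with $|\sin ky|\le\min\{1,|ky|\}$, this gives the first two bounds in (a).

For (b), use $-\mu_-=2\lambda-ick+O(k^2)$ to write
\[
F=(\rho_0-ik\rho_1)\,\mathbf p(k,\sigma)+O\big(k^2\jb\zeta^2e^{-\delta\sigma k^2}\big),\qquad
\mathbf p=\frac{e^{-ik\theta+\sigma\mu_0(k)}}{2\Lambda(\eta-ik)}\binom1{\mu_+}.
\]
Here $\mathbf p=(2\lambda)^{-1}e^{-\alpha\sigma k^2}e_1+O(|k|e^{-\delta\sigma k^2})$. Its odd part satisfies $\mathbf p_o=O(|k|e^{-\delta\sigma k^2})$ and $\partial_\sigma\mathbf p_o=O(|k|^3e^{-\delta\sigma k^2})$. Replacing $\sigma$ by $t$, we obtain
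\[
F_o=\rho_0\,\mathbf p_o(k,t)-\frac{ik\rho_1}{2\lambda}e^{-\alpha tk^2}e_1+O\big(\jb\zeta^2(k^2+s|k|^3)e^{-\delta tk^2}\big).
\]
Integration gives the first formula. The second follows by integrating
\[
e^{ik(\xi-\zeta)+\sigma\mu_0}\,e_1\cdot\Pi\bh=\frac{\rho_0}{2\lambda}e^{-\alpha tk^2}+O\big((|k|\jb\zeta+sk^2)e^{-\delta tk^2}\big).\qedhere
\]
\end{proof}

\section{The front as an absorbing wall}\label{s:wall}

Let $w$ be the weighted difference of two solutions. We measure the source in \eqref{e:duh} by
\[
J(t)=\sum_n\jb\xi^2\,|m_n(t)w_n(t)| .
\]
The next result says that $w$ decays near the front as fast as the odd part of the free solution does, up to a factor $T^\eps$.

\begin{prop}\label{p:wall}
Let $0\le p\le\frac32$, $\eps>0$, $T\ge T_0(p,\eps)$ and $K\ge T^{-3}$. Let $u,\tilde u$ be $T$-tame on $[0,T]$. Suppose that $|\bw_n(0)|\le K\jb n$ for $|n|\le\sqrt T$, and that
\begin{equation}\label{e:free}
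\Big|\sum_{n'}\Gamma(t,n;0,n')\bw_{n'}(0)\Big|\le K\jb\xi\jb t^{-p}\qquad\text{for }|\xi|\le\sqrt T,\ 0\le t\le T .
\end{equation}
Then, in the same range,
\[
J(t)+\jb\xi^{-1}|\bw_n(t)|\le KT^\eps\jb t^{-p}.
\]
\end{prop}

\begin{proof}
Set $L=\log^2T$ and $\ell=L^6$. By tameness and \eqref{e:w},
\begin{equation}\label{e:negl}
\sup_{\xi\le-L}|\bw_n|+\sum_{|\xi|\ge L}\jb\xi^2|m_nw_n|\le T^{-5}\le K\jb t^{-p}.
\end{equation}
Let $z$ and $W$ be as in Lemma \ref{l:local}. Divide $[0,T]$ into the blocks $I_i=[i\ell^2,(i+1)\ell^2]\cap[0,T]$, and define
\[
\|g\|_*=\max_i\,(1+i)^p\,\ell^{-1}\|g\|_{L^2(I_i)} .
\]

\emph{Step 1: the source controls $W$.}
Sites with $\xi\le-\ell/2$ are covered by \eqref{e:negl}. For $\ell/2\le\xi\le3\ell$, subtract the formulas \eqref{e:duh} at $n$ and $n^*$, and use \eqref{e:negl} at $n^*$. With \eqref{e:free} and Lemma \ref{l:ker}(a),
\[
W(t)\le CK\ell\jb t^{-p}+C\int_0^tk(t-s)J(s)\,ds,\qquad k(\sigma)=\min\{\jb\sigma^{-1},\ell\jb\sigma^{-3/2}\}.
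\]
For $t\in I_i$, the contribution of $I_{i-1}\cup I_i$ is estimated by Young's inequality and $\|k\|_{L^1(0,2\ell^2)}\le C\log\ell$. A block with $i'\le i-2$ contributes at most $C(i-i')^{-3/2}\ell^{-1}\|J\|_{L^2(I_{i'})}$. Since $p\le\frac32$, we have $\sum_{i'<i}(i-i')^{-3/2}(1+i')^{-p}\le C(1+i)^{-p}$. Hence
\begin{equation}\label{e:W}
\|W\|_*\le CK\ell+C\log\ell\,\|J\|_* .
\end{equation}

\emph{Step 2: $W$ controls the source.}
Initially $E(z)\le CK^2\ell^3$. Lemma \ref{l:local} and Gronwall's inequality give
\begin{equation}\label{e:blocks}
\sup_{I_i}E(z)+\int_{I_i}D(z)\,dt\le C(1+i)^{-2p}\big(K^2\ell^3+\ell\|W\|_*^2\big).
\end{equation}
Since $z=w$ for $|\xi|\le L$, Cauchy--Schwarz and \eqref{e:negl} give $J\le CL^{5/2}D(z)^{1/2}+T^{-5}$. Therefore
\begin{equation}\label{e:J}
\|J\|_*\le CL^{5/2}\big(K\ell^{1/2}+\ell^{-1/2}\|W\|_*\big).
\end{equation}

\emph{Step 3: closing the estimates.}
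The norm $\|J\|_*$ is finite, and $L^{5/2}\ell^{-1/2}\log\ell\to0$ as $T\to\infty$. So \eqref{e:W} and \eqref{e:J} yield $\|J\|_*\le CK\ell$ and $\|W\|_*\le CK\ell^2$. Inserting this into \eqref{e:blocks} gives
\[
|\bw_n(t)|\le CK\ell^6\jb t^{-p}\quad\text{for }|\xi|\le\ell,\qquad\text{and hence}\qquad J(t)\le CK\ell^7\jb t^{-p}.
\]
For $\ell\le\xi\le\sqrt T$, subtract the formulas \eqref{e:duh} at $n$ and $n^*$ again. The first bound in Lemma \ref{l:ker}(a) gives $|\bw_n(t)|\le CK\ell^7\jb\xi\jb t^{-p}$. The range $\xi\le-\ell$ is covered by \eqref{e:negl}. Finally, $C\ell^7\le T^\eps$ for large $T$.
\end{proof}

\section{The leading edge}\label{s:edge}

For data in $\X$ the sum $\sum_n\jb n^2|\bv_n(t)|$ stays finite, because \eqref{e:w} is a linear equation with bounded coefficients. Define
\[
M_0(t)=\sum_n\rho_0(\bv_n),\qquad M_1(t)=\sum_n\rho_1(\bv_n,\xi).
\]
Summing \eqref{e:w} with $\tilde u=0$, and using $\lambda c=\sum jB_j$, we find
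\begin{equation}\label{e:mom}
\dot M_0=-\sum_nm_nv_n,\qquad\dot M_1=-\sum_n\xi\,m_nv_n .
\end{equation}

\begin{prop}\label{p:edge}
The limits $M_i(\infty)$ exist, and $M_0(\infty)=0$. The function
\[
\beta=\frac{M_1(\infty)}{4\lambda\sqrt\pi\,\alpha^{3/2}}
\]
is continuous on $\X$. For $t\ge1$ and all $n$,
\begin{equation}\label{e:edge}
\bv_n(t)=\beta\,\xi_+t^{-3/2}e^{-\xi^2/4\alpha t}\,e_1+O\big(t^{-3/2+\eps}\jb{\xi/\sqrt t}\big).
\end{equation}
\end{prop}

\begin{proof}
By Lemmas \ref{l:apriori} and \ref{l:ker}(a), Proposition \ref{p:wall} applies with $\tilde u=0$, $p=\frac32$, $T=t$ and a constant $K$. Together with \eqref{e:negl}, it gives
\begin{equation}\label{e:decay}
J(t)+\sup_{\xi\le1}|\bv_n(t)|\le Ct^{-3/2+\eps},
\end{equation}
uniformly on bounded subsets of $\X$. By \eqref{e:mom}, $M_i(t)=M_i(\infty)+O(t^{-1/2+\eps})$ with the same uniformity. For fixed $t$, $M_1(t)$ depends continuously on the datum, by \eqref{e:w}. Hence $\beta$ is continuous.

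Evaluate \eqref{e:duh} at the site with $0\le\xi<1$. Sources with $s\ge t/2$ contribute $O(t^{-1+\eps})$, by \eqref{e:ker}. To the datum and the earlier sources we apply the second formula in Lemma \ref{l:ker}(b). By \eqref{e:mom}, their masses add up to $M_0(t/2)$. Thus
\[
v_n(t)=\frac{M_0(t/2)}{2\lambda\sqrt{4\pi\alpha t}}+O(t^{-1+\eps}).
\]
Comparison with \eqref{e:decay} shows that $M_0(\infty)=0$.

For $\xi\le0$, \eqref{e:edge} is contained in \eqref{e:decay}. For $\xi>0$, subtract the formulas \eqref{e:duh} at $n$ and $n^*$. The term $\bv_{n^*}(t)$ is $O(t^{-3/2+\eps})$ by \eqref{e:decay}. So is the contribution of sources with $s\ge t/2$, by the second bound in Lemma \ref{l:ker}(a). By Lemma \ref{l:ker}(b) and \eqref{e:mom}, the remaining terms add up to
\[
M_1(t/2)\frac{y\,e^{-y^2/4\alpha t}}{4\lambda\sqrt\pi(\alpha t)^{3/2}}\,e_1+M_0(t/2)\mathbf R+O(\jb\xi t^{-2+\eps}).
\]
Now replace $M_i(t/2)$ by $M_i(\infty)$ and $y$ by $\xi$.
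\end{proof}

We next compute the effect on $\beta$ of a perturbation far ahead of the front.

\begin{prop}\label{p:far}
Let $\bu^0\in\X$ and let $\bphi$ be finitely supported. As $N\to\infty$, uniformly in $N^{-3}\le a\le1$,
\[
\beta\big(\bu^0+ae^{-\eta N}\bphi_{\cdot-N}\big)-\beta(\bu^0)=\frac{aN\,(\mathfrak m(\bphi)+o(1))}{4\lambda\sqrt\pi\,\alpha^{3/2}} .
\]
\end{prop}

\begin{proof}
Let $w$ be the weighted difference of the two solutions. Its datum is $O(a)$ and is supported within a fixed distance of $N$. Its first moment is $aN\mathfrak m(\bphi)+O(a)$. The constant in Lemma \ref{l:apriori} is uniform in $N$ and $a$.

The geometric mean of the first and third bounds in Lemma \ref{l:ker}(a) gives \eqref{e:free} with $p=\frac54$ and $K=CaN^{1/2}$. Proposition \ref{p:wall} with $T=\max\{t,N\}$ yields $J(t)\le CaN^{1/2}(t+N)^\eps\jb t^{-5/4}$. The identity \eqref{e:mom} also holds for $w$. So the first moment of $w$ changes by at most $\int_0^\infty J\,dt\le CaN^{1/2+\eps}$.
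\end{proof}

\section{Selection of the front --- proof of Theorem \ref{t:main}}\label{s:main}

Fix a small $\eps>0$ and let $\varsigma\in\{-1,0,1\}$. We say that a solution is \emph{prepared at scale $\sigma$ with slope $\varsigma$} if it is $\sigma$-tame on $[-\sigma,\sigma]$ and satisfies there
\begin{equation}\label{e:prep}
|\bv_n(t)-\varsigma\,\xi_+e_1|\le\sigma^\eps\jb{\xi/\sqrt\sigma}^3\qquad\text{for all }n .
\end{equation}
This condition allows the solution to be far from any front where $\xi=O(1)$. The slope nevertheless determines the solution there.

\begin{lemma}\label{l:lock}
If $u$ and $\tilde u$ are prepared at the same large scale $\sigma$ with the same slope, then
\[
|\bv_n(t)-\tilde\bv_n(t)|\le\sigma^{3\eps-1/2}\jb\xi\qquad\text{for }|t|\le\sigma/2,\ |\xi|\le\sqrt\sigma .
\]
\end{lemma}

\begin{proof}
Choose $\sigma'\in(\sigma-1/c,\sigma]$ with $c\sigma'\in\Z$. The translation $(n,t)\mapsto(n+c\sigma',t+\sigma')$ preserves $\xi$ and moves the time $-\sigma'$ to $0$. The difference then has initial values bounded by $2\sigma^\eps\jb{n/\sqrt\sigma}^3$. Lemma \ref{l:ker}(c) with $r=\sqrt\sigma$ gives \eqref{e:free} with $p=\frac12$, $K=C\sigma^\eps$ and $T=\sigma+\sigma'$. Apply Proposition \ref{p:wall}.
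\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We begin with (ii). The set $\mathcal U$ is open since $\beta$ is continuous. Suppose $\beta(\bu^0)=0$. Apply Proposition \ref{p:far} with $a=N^{-3}$ and with $\bphi$ a unit velocity at the origin. The perturbed datum lies in $\mathcal U$ for large $N$, and the perturbation has norm $N^{-1}$ in $\X$.

Translating a datum one site to the right multiplies $\beta$ by $e^\eta$, because $M_0(\infty)=0$. Every small $\delta>0$ can be written as $ae^{-\eta N}$ with $e^{-\eta}\le a\le1$. Proposition \ref{p:far} with $\bu^0=0$ then shows that $\beta(\delta\bphi)$ has the sign of $\mathfrak m(\bphi)$. This proves (ii), and shows that both signs occur.

For (i) and (iii), let $\varsigma=\operatorname{sign}\beta(\bu^0)$. If $\varsigma=0$, define $X(t)$ with $1$ in place of $|\beta|$. For large integers $N$ define $t_N$ by $X(t_N)=N$, and consider the translates
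\[
u^N_n(t)=u_{N+n}(t_N+t).
\]
Their weighted versions are $\bv^N_n(t)=b_N^{-1}\bv_{N+n}(t_N+t)$, where $b_N=e^{\eta(N-ct_N)}$. For $\varsigma\ne0$ we have $b_N=|\beta|t_N^{-3/2}$, and for $\varsigma=0$ we have $b_N=t_N^{-3/2}$. The comoving variable is shifted by $O(\log N)$.

Let $\sigma=N^{2/3}$ and $N\le N'\le2N$. By Lemma \ref{l:apriori}, $u^{N'}$ is $\sigma$-tame on $[-\sigma,\sigma]$. By \eqref{e:edge}, with $\eps/2$ in place of $\eps$, we have on this interval
\[
|\bv^{N'}_n(t)-\varsigma\,\xi_+e_1|\le C\Big(N^{\eps/2}\jb{\xi/\sqrt N}+\frac{\sigma|\xi|+|\xi|^3}{N}\Big)\le\sigma^\eps\jb{\xi/\sqrt\sigma}^3 .
\]
So all these translates are prepared at scale $\sigma$ with slope $\varsigma$. Apply Lemma \ref{l:lock} and sum over dyadic values of $N$. We find that $u^N$ converges locally uniformly to a solution $u^\infty$ defined for all $t\in\R$, and
\begin{equation}\label{e:rate}
|\bv^N_n(t)-\bv^\infty_n(t)|\le CN^{2\eps-1/3}\jb\xi\qquad\text{for }|t|\le\tfrac12N^{2/3},\ |\xi|\le N^{1/3}.
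\end{equation}

By Lemma \ref{l:lock}, the limit is the same for all data with the same $\varsigma$. In particular it vanishes when $\varsigma=0$. We have $u^{N+1}_n(t)=u^N_{n+1}(t+t_{N+1}-t_N)$ and $t_{N+1}-t_N\to1/c$. Hence $u^\infty_n(t)=u^\infty_{n+1}(t+1/c)$, that is, $u^\infty_n(t)=q_\varsigma(n-ct)$ for a profile $q_\varsigma$.

Combining \eqref{e:prep} and \eqref{e:rate} with $N$ comparable to $\jb\xi^3$ gives
\[
|\bv^\infty_n(t)-\varsigma\,\xi_+e_1|\le C\jb\xi^{6\eps}.
\]
This proves the stated asymptotics of $q_\pm$. With the equation, it also bounds $q_\varsigma$, $q_\varsigma'$ and $q_\varsigma''$ by $C\jb xe^{-\eta x}$.

For $t\in[t_N,t_{N+1}]$ we have $X(t)=N+c(t-t_N)+O(1/t)$. So \eqref{e:rate} implies \eqref{e:conv}, after renaming $\eps$. The right side of \eqref{e:conv} tends to zero uniformly for $x\ge-\frac1{4\eta}\log t$. For $x>t^{1/4}$, the solution and the front both tend to zero, the former by Lemma \ref{l:apriori}. This proves (i). The case $\varsigma=0$ is (iii).
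\end{proof}

\section{The selected kink --- proof of Theorem \ref{t:kink}}\label{s:kink}

We construct a monotone kink with speed $c$ and identify it with $q_+$ by Lemma \ref{l:lock}. Although \eqref{e:eq} has no comparison principle, its traveling wave equation at this speed can be rewritten as a monotone integral equation, of the type studied for neural fields in \cite{EM}.

\emph{Step 1: a positive kernel.}
Let $\Phi(u)=u-f(u)$. This function is nondecreasing and is $O(u^2)$ at $0$. The traveling wave equation is
\begin{equation}\label{e:tw}
q+\sum_j\kappa_j\big(q(\cdot+j)-2q+q(\cdot-j)\big)-c^2q''=\Phi(q).
\end{equation}
The symbol of the left side, acting on $e^{\nu x}$, factors as
\[
d(\nu)=\Lambda(\nu)^2-c^2\nu^2=(\eta^2-\nu^2)\big(c^2-\hat H(\nu)\big),
\]
where $\hat H(\nu)=\int H(x)e^{\nu x}dx$ and $H(x)=\eta^{-1}\sum_j\kappa_j\sinh\big(\eta(j-|x|)_+\big)$. By \eqref{e:key}, $\hat H(\eta)=c^2$. Since $H\ge0$ is even, $|\hat H(\nu)|<c^2$ for $|\operatorname{Re}\nu|\le\eta$ and $\nu\ne\pm\eta$. The left side of \eqref{e:tw} is therefore inverted by convolution with
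\[
G=\frac{e^{-\eta|\cdot|}}{2\eta}*\sum_{i\ge0}c^{-2i-2}H^{*i}.
\]
The kernel $G$ is positive, even, and nonincreasing in $|x|$. Its integral is $1/d(0)=1$.

In vertical strips $1/d(\nu)=O(|\nu|^{-2})$ at infinity, and $d(\nu)=2\lambda\alpha(\nu-\eta)^2+O((\nu-\eta)^3)$. Shifting the inversion contour past $\nu=\eta$ gives
\begin{equation}\label{e:G}
e^{\eta x}G(x)=\frac{x_+}{2\lambda\alpha}+O(1),\qquad x\in\R .
\end{equation}

\emph{Step 2: a monotone solution.}
With $q=u_*-Y$, the equation $q=G*\Phi(q)$ becomes $Y=G*\Psi(Y)$, where $\Psi(Y)=Y+f(u_*-Y)$. On $[-u_*,u_*]$ the map $\Psi$ is odd and nondecreasing. It satisfies $\Psi'(0)>1$, and its fixed points there are $0$ and $\pm u_*$.

On odd functions, convolution with $G$ acts through the kernel $G(x-x')-G(x+x')$, which is nonnegative for $x,x'>0$. Start from $Y_0=u_*\operatorname{sign}$ and put $Y_{i+1}=G*\Psi(Y_i)$. These functions are odd and nondecreasing, and on $(0,\infty)$ they decrease with $i$. Their limit $Y$ solves the equation.

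To see that $Y\ne0$, restrict the kernel to $L^2(0,r)$. The resulting operator is compact and symmetric, and its top eigenvalue tends to $1$ as $r\to\infty$, by the Rayleigh quotient. For large $r$ this eigenvalue exceeds $1/\Psi'(0)$, and it has a bounded eigenfunction $\varphi\ge0$. A small multiple of $\varphi$, extended by zero and then oddly, is a subsolution. It lies below every $Y_i$ on $(0,\infty)$. So $Y(\infty)$ is a positive fixed point of $\Psi$, that is, $Y(\infty)=u_*$. Thus $q$ is a nonincreasing solution of \eqref{e:tw} from $2u_*$ to $0$.

\emph{Step 3: the tail.}
Let $\nu=3\eta/4$ and $0<\delta<d(\nu)$. Note that $d(\nu)<1$. Since $q(\infty)=0$, we have $\Phi(q)\le\delta q+C\,1_{x\le x_0}$ for some $x_0$. Iterating $q\le\delta\,G*q+C\,G*1_{x\le x_0}$ gives $q\le Ce^{-\nu x}$. Hence $\Phi(q)=O(e^{-3\eta x/2})$, and \eqref{e:G} yields
\[
e^{\eta x}q(x)=b\,x_++O(1),\qquad b=\frac1{2\lambda\alpha}\int e^{\eta x}\Phi(q(x))\,dx>0 .
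\]
After a translation we may assume $b=1$. The function $xe^{-\eta x}$ solves the linearization of \eqref{e:tw} at zero. So $q-xe^{-\eta x}$ and its second derivative are $O(e^{-\eta x})$ for $x\ge0$, and by interpolation so is its first derivative. For $x\le0$, $q$ and $q'$ are bounded.

It follows that the solution $q(n-ct)$ is prepared with slope $1$ at every large scale. Lemma \ref{l:lock}, applied to it and the translates $u^N$ of Section \ref{s:main}, gives $q=q_+$. If $f$ is odd, then $q_-=-q_+$ by symmetry. \qed

\section{Examples and discussion}\label{s:disc}

\noindent\textbf{The row of pendula.}
For \eqref{e:FK}, the rate $\eta_*$ solves $\kappa\eta\sinh\eta=1+2\kappa(\cosh\eta-1)$. For $\kappa=1$ one finds $\eta_*\approx1.77$ and $c_*\approx1.27$. By Theorem \ref{t:main}(ii), any sufficiently gentle push of a single pendulum launches the kink of Theorem \ref{t:kink}. By reflection, it also launches the mirror image of this kink to the left.

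\noindent\textbf{Double-well chains.}
Periodicity of $f$ plays no role in Theorem \ref{t:main}. It applies, for instance, to the double-well force $f(u)=2\tanh u-u$, with any attractive coupling of finite range. The $\phi^4$ force $u-u^3$ is not covered, because its derivative is not bounded below.

\noindent\textbf{The wake.}
The kink leaves behind the unstable state $2\pi$, and we expect further kinks to follow it. A formal energy balance suggests that the $j$th kink is located at $c_*t-\frac{4j-1}{2\eta_*}\log t+O(1)$. This is the law found by Khruslov \cite{Kh} for the solitons that emerge from a step in the Korteweg--de Vries equation. We have proved only the case $j=1$.

\noindent\textbf{Other conservative systems.}
The proof uses three properties of \eqref{e:eq}: the weighted contraction, a polynomial bound in the wake, and a diffusive leading edge. It also uses, implicitly, that the front outruns all linear waves. This last property fails for the modulational instability of Schr\"odinger equations, and our result does not settle the conjecture of \cite{BLMT} for them.

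\end{document}
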